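# The longest shortest fence in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $n\ge3$ the ball uniquely maximizes the least area of a bisecting hypersurface among convex bodies of given volume. This solves the higher-dimensional form of Pólya's fencing problem. We also show that balls minimize the mean-value Poincaré–Sobolev constants in $BV$ among all domains. In high dimensions we remove convexity from the fencing problem, find the sharp constant in the width–volume inequality for hypersurfaces, and prove the convex body isoperimetric conjecture at every fixed volume fraction.

## 1. Introduction

Let $B$ be the unit ball of $\mathbb R^n$ and $\omega_n=|B|$. For an open set $\Omega$ with $|\Omega|=\omega_n$ and $0<v<1$, put
$$I_\Omega(v)=\inf\{P(E;\Omega):E\subset\Omega,\ |E|=v|\Omega|\},$$
where $P(E;\Omega)$ is the relative perimeter. In $B$ the minimizers are cut off by spheres or hyperplanes orthogonal to $\partial B$ [3]. In particular $I_B(\frac12)=\omega_{n-1}$.

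**Previous results.** Pólya [13] asked which planar convex set of given area has the longest shortest bisecting curve, and settled the centrally symmetric case. Esposito, Ferone, Kawohl, Nitsch and Trombetti [7] proved that it is the disc. Straight cuts do not suffice for this, as Auerbach's triangle shows. They deduced that the disc has the smallest Poincaré–Sobolev constant among planar convex sets, addressing [4, Problem 4]. Cianchi, Ferone, Nitsch and Trombetti [6] proved the analogous statements for boundary traces, where $\partial\Omega$ is bisected instead of $\Omega$, in all dimensions.

The *convex body isoperimetric conjecture* asserts that $I_K(v)\le I_B(v)$ for all convex $K$, all $v$ and all $n$. Beyond [7], it is known for special planar classes, such as regular polygons and perturbations of the disc [2, 15]. To my knowledge, no volume fraction had been settled for all convex bodies in any dimension $n\ge3$, and no fraction other than $\frac12$ in any dimension.

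**New results.** All sets below have volume $\omega_n$, and "ball" is understood up to null sets.

**Theorem 1.** *Let $n\ge3$ and let $K\subset\mathbb R^n$ be open and convex. Then $I_K(\frac12)\le\omega_{n-1}$, with equality only if $K$ is a ball.*

**Theorem 2.** *Let $n\ge2$, let $1\le q\le\frac n{n-1}$, and let $\Omega\subset\mathbb R^n$ be any open set other than a ball. Write $u_\Omega$ for the mean of $u$. Then the best constant in*
$$\|u-u_\Omega\|_{L^q(\Omega)}\le C\|Du\|(\Omega),\qquad u\in BV(\Omega),$$
*is strictly larger than $\omega_n^{1/q}/(2\omega_{n-1})$.*

This number is the best constant for $B$, by [5] and Hölder's inequality.

**Theorem 3.** *There is $n_0$ such that, for $n\ge n_0$, every measurable $\Omega\subset\mathbb R^n$ satisfies*
$$\frac1{|S^{n-1}|}\int_{S^{n-1}}\operatorname*{ess\,sup}_{t\in\mathbb R}\mathcal H^{n-1}(\Omega\cap\{x\cdot\theta=t\})\,\mathrm d\theta\le\omega_{n-1},$$
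*with equality only for balls.*

For open sets the essential supremum is a supremum. So in high dimensions every open set other than a ball is swept out by parallel hyperplane sections of area less than $\omega_{n-1}$. Such bounds were known with non-sharp constants [8, 11]. Theorem 3 gives the sharp constant in Guth's width–volume inequality [10] in codimension one, and it extends Theorem 1 to all open sets, when $n\ge n_0$. It fails in the plane, for instance for the equilateral triangle.

**Theorem 4.** *For every $v_0>0$ there is $n_1$ with the following property. If $n\ge n_1$, $v\in[v_0,1-v_0]$ and $K\subset\mathbb R^n$ is open and convex, then $I_K(v)\le I_B(v)$, with equality only for balls.*

For $1\le q\le \frac n{n-1}$, the best constant in $\|u-\operatorname{med}u\|_{L^q}\le C\|Du\|(\Omega)$ is $\sup_{v\le1/2}(v\omega_n)^{1/q}/I_\Omega(v)$. For $B$ the supremum is attained at $v=\frac12$. Hence balls uniquely minimize this constant among convex sets in every dimension, and among all open sets when $n\ge n_0$. For $q=1$ this is the Szegő–Weinberger inequality for the $1$-Laplacian.

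The thresholds $n_0,n_1$ are not computed, and the conjecture for all $v$ in a fixed dimension is not proved here.

**Method.** On average, the hyperplane sections through a fixed point are no larger than those of the ball, but they do not bisect. In §3 we bend each section to correct its imbalance, at a quadratic cost. In §4 we show that, for a suitable centre, the total cost is less than the gain. The centring follows Weinberger [16]. Section 5 proves Theorems 1 and 2. Section 6 proves Theorems 3 and 4 by a separate argument.

## 2. Notation and standard facts

Put $d=n-1$. The symbols $\mathbb E$, $\mathbb P$ and the $L^2$ norm $\|\cdot\|$ refer to the uniform probability on $S^{n-1}$, unless other random variables are named. We write $\mathbb E_{\theta^\perp}$ for the average over $S^{n-1}\cap\theta^\perp$. Averaging it over $\theta$ gives $\mathbb E$. Set
$$\mu=\mu_n=\mathbb E|\theta_1|=\frac{2\omega_d}{n\omega_n}.$$
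For $n=2,\dots,7$ its values are $\frac2\pi,\frac12,\frac4{3\pi},\frac38,\frac{16}{15\pi},\frac5{16}$. Also
$$\frac2{\pi n}\le\mu^2\le\frac2{\pi d},\qquad \mathbb E\,\theta_1\mathbf 1_{\theta_1>x}=\frac\mu2(1-x^2)^{d/2}\quad(0\le x\le1).\tag{2.1}$$

We use three known results.

**(F1)** If $K$ is convex, then $I_K^{n/d}$ is concave (Kuwert, E. Milman; see [14]).

**(F2)** The hemispherical transform $Hf(\theta)=\mathbb E_\xi\operatorname{sgn}(\theta\cdot\xi)f(\xi)$ is self-adjoint and annihilates even functions. On spherical harmonics of odd degree $j$ it is multiplication by $h_j$, where $h_1=\mu$ and $h_{j+2}=-\frac j{j+n}h_j$ (see [9]). Thus $\|Hf\|\le\frac\mu{n+1}\|f\|$ if $f$ is orthogonal to the linear functions. The kernel of $H^2$ is $\frac2\pi\arcsin(\xi\cdot\eta)$.

**(F3)** If $k$ is bounded and nondecreasing, then spherical caps maximize $\iint_{G\times G}k(\xi\cdot\eta)$ among sets $G\subset S^{n-1}$ of given measure [1].

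Define
$$\Psi(r)=d\cdot r^n-nr^d+1=nd\int_1^r(s-1)s^{d-1}\,\mathrm ds\ \ge0.$$
For $n\ge3$ define the positive constants
$$\kappa=\frac{nd}{n+1}\mu^2,\qquad a=1-\frac\kappa{4d},\qquad b=a-\frac54\kappa.$$
Let $\Psi_*=a\Psi$ on $[1,\infty)$ and $\Psi_*=b\Psi$ on $[0,1]$, and put
$$\Xi(x)=\sup_{r\ge0}\{d\cdot x(r^n-1)-\Psi_*(r)\}\ \ge0.\tag{2.2}$$
For $x<1$, the same supremum with $\Psi$ in place of $\Psi_*$ equals
$$\Xi_0(x)=(1-x)^{-d}-1-d\cdot x.$$
Hence $\Xi(x)=a\Xi_0(x/a)$ for $0\le x<a$, and $\Xi(x)=b\Xi_0(x/b)$ for $x\le0$.

For a set $\Omega$, the normalized area and imbalance of a central section are
$$A(\theta)=\frac{\mathcal H^d(\Omega\cap\theta^\perp)}{\omega_d},\qquad M(\theta)=\frac1{\omega_n}\int_\Omega\operatorname{sgn}(x\cdot\theta)\,\mathrm dx.$$

## 3. Bending a section

In this section $n\ge3$, $K$ is convex, $0\in K$, and $I_K(\frac12)\ge\omega_d$. By (F1), every $E\subset K$ satisfies
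$$\left(\frac{P(E;K)}{\omega_d}\right)^{n/d}\ge1-\left|1-\frac{2|E|}{\omega_n}\right|.\tag{3.1}$$
Let $\rho$ be the radial function of $K$. Then $\mathbb E\rho^n=1$, $A(\theta)=\mathbb E_{\theta^\perp}\rho^d$ and $M=H(\rho^n)$. Put
$$w(\theta)=\min\{1,A(\theta)^{1/d}\},\qquad \Gamma(\theta)=\mathbb E_{\theta^\perp}\Psi(\min\{1,\rho/w(\theta)\}).$$

**Proposition 5.** *For every $\theta$,*
$$ad\,(1-w^n)\le\max_{|s|\le1}\Big(d\cdot sM-\frac\kappa4s^2\Big)+\frac54\kappa w^n\Gamma.$$

*Proof.* We may assume $M(\theta)\ge0$. Since $ad=d-\kappa/4$, it suffices to find $s\in[0,1]$ with
$$d\,(1-w^n)\le d\cdot sM-\frac\kappa4w^ns^2+\frac54\kappa w^n\Gamma.\tag{3.2}$$
If $w=1$, take $s=0$. Otherwise $A=w^d$, and (3.1) gives $1-w^n\le M$. So $s=1$ works if $\Gamma\ge\frac15$. Assume from now on that $w<1$ and $\Gamma<\frac15$.

Let $K'=K/w$ and $D=K'\cap B\cap\theta^\perp$. Let $u$ be the gauge (Minkowski functional) of $D$ in $\theta^\perp$. On the unit sphere of $\theta^\perp$ we have $u=\max\{1,w/\rho\}$. With $\nabla$ the Euclidean gradient in $\theta^\perp$, put
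$$V=\mathbb E_{\theta^\perp}u^{-d},\qquad U=\mathbb E_{\theta^\perp}u^{-d}|\nabla u|^2.$$

*Step 1: $U\le\mathbb E_{\theta^\perp}\tilde u$, where $\tilde u=u$ if $u\le4$ and $\tilde u=6$ otherwise.*

Let $r_0$ be the distance from $0$ to the relative boundary of $D$. Then $|\nabla u|\le1/r_0$, and $D$ lies in a half-space $\{x\cdot e<r_0\}$ with $|e|=1$. Therefore
$$\frac15>\Gamma=\frac n{\omega_d}\int_{(B\cap\theta^\perp)\setminus D}(1-|x|)\,\mathrm dx\ge\frac12-\frac{n\omega_{d-1}}{d\,\omega_d}r_0.$$
So $1/r_0\le\frac53n\mu_d$. If $d=2$, this gives $u<4$ on the sphere. If $d\ge3$, it gives $|\nabla u|^2\le8(d-1)$, by (2.1).

Since $u$ is convex and $1$-homogeneous, $\Delta_Su+(d-1)u\ge0$ on the sphere, as a distribution. Test this with the nonnegative Lipschitz function $\min\{1,4/u\}-u^{1-d}$. Using $|\nabla u|^2=u^2+|\nabla_Su|^2$, we get
$$U\le\mathbb E_{\theta^\perp}\left[\min\{u,4\}+\frac{4|\nabla_Su|^2}{(d-1)u^2}\mathbf 1_{u>4}\right]\le\mathbb E_{\theta^\perp}\tilde u.$$

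*Step 2: $\frac12V-0.13\,U+\frac54\Gamma\ge\frac14$.*

Put $r=1/u\in(0,1]$ and $y=r^d$. By Step 1 it suffices to show that
$$J:=\tfrac12y-0.13\,\tilde u+\tfrac54\Psi(r)\ge\tfrac14.$$
We have three lower bounds for $\Psi$:
$$\Psi\ge1-3r^2+2r^3,\qquad \Psi\ge y\log y-y+1,\qquad \Psi\ge\frac n{2d}(1-y)^2.$$
The first holds because $1-\Psi=r^d(1+d(1-r))$ decreases in $d$. The second follows from $d(y^{1/d}-1)\ge\log y$. The third follows from $\partial_y^2\Psi\ge n/d$. There are four cases.

- If $r<\frac14$, then $J\ge\frac54\cdot\frac{27}{32}-0.78>0.27$.
- If $\frac14\le r\le\frac12$, then $J\ge\frac54(1-3r^2+2r^3)-0.13/r$. This function is concave there and exceeds $0.36$ at both ends.
- If $r\ge\frac12$ and $y\le\frac13$, then $J\ge\frac y2+\frac54(y\log y-y+1)-0.26$. This decreases in $y$ and exceeds $0.28$ at $y=\frac13$.
- If $y\ge\frac13$, convexity gives $u=y^{-1/d}\le1+2.2(1-y)/d$. Minimizing a quadratic in $1-y$ yields
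$$J\ge0.37-\frac{(1+0.572/d)^2}{10(1+1/d)}>0.25.$$

*Step 3: the competitor.*

For $0\le s\le1$ define on $\theta^\perp$ the function $g_s=\frac{\mu s}4(1-u^2)_+$, a trial function with similar level sets as in [12]. Put
$$E_s=K'\cap\{x+t\theta:x\in\theta^\perp,\ t<g_s(x)\}.$$
Integration in polar coordinates gives
$$\frac2{\omega_n}\int g_s=\frac{\kappa sV}{2d},\qquad \alpha:=\frac1{2\omega_d}\int|\nabla g_s|^2=\frac{\kappa s^2U}{8n}.$$
The graph of $g_s$ may leave $K'$. Let $\beta\omega_d$ be the measure of $\{x\in D:x+g_s(x)\theta\notin K'\}$. Since $K'\cap\theta^\perp$ has area $\omega_d$,
$$P(E_s;K')\le\omega_d(1+\alpha-\beta).$$
Over the rest of $D$, the segment from $x$ to the graph lies in $K'$, by convexity. Put $M_s=1-2|wE_s|/\omega_n$, so that $M_0=M$. Since $g_s\le\mu/4$ and $n\mu^2\le1$,
$$M-M_s\ge w^n\Big(\frac{\kappa sV}{2d}-\beta\Big).$$

Let $s$ be the first zero of the continuous function $M_s$ in $[0,1]$, or $s=1$ if there is none. In both cases $|M_s|=sM_s$. Apply (3.1) to $wE_s$:
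$$w^n\big((1+\alpha)^{n/d}-\beta\big)\ge w^n(1+\alpha-\beta)^{n/d}\ge1-sM+w^n\Big(\frac{\kappa s^2V}{2d}-\beta\Big).$$
The terms in $\beta$ cancel. Since $U\le6$, we have $\alpha/(2d)\le6/256$, and so
$$d\big((1+\alpha)^{n/d}-1\big)\le n\alpha\Big(1+\frac\alpha{2d}\Big)\le0.13\,\kappa s^2U.$$
Thus $d(1-w^n)\le d\cdot sM-\kappa w^ns^2(\frac12V-0.13\,U)$. Step 2 now gives (3.2). ∎

## 4. An inequality for the hemispherical transform

**Proposition 6.** *Let $n\ge3$. Let $\sigma$ be odd and orthogonal to the linear functions, with $0<\|\sigma\|\le1$, and let $\phi=H\sigma$. If $n\le5$, assume also that $|\phi|\le0.47$. Then*
$$\mathbb E\,\Xi(\phi)<\frac\kappa4\|\sigma\|^2.$$
*The extra assumption holds whenever $|\sigma|\le1$.*

*Proof.* We begin with the last assertion. Choose $x_0$ with $(1-x_0^2)^{d/2}=\frac12$. By orthogonality and (2.1),
$$|\phi|\le\mathbb E\,|\operatorname{sgn}\theta_1-\theta_1/x_0|=2\,\mathbb P(|\theta_1|<x_0)-1.$$
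For $n=3,4,5$ this is less than $0.415$, $0.448$, $0.466$ respectively.

Decreasing $a$ or $b$ increases $\Xi$. So in the rest of this proof we may replace $a,b$ by positive lower bounds. Since $\phi$ is odd, $\mathbb E\,\Xi(\phi)=\frac12\mathbb E\,Q(|\phi|)$, where for $0\le x<a$
$$Q(x)=\Xi(x)+\Xi(-x)=a\big[(1-x/a)^{-d}-1\big]+b\big[(1+x/b)^{-d}-1\big].$$
The function $Q(x)/x^2=\int_0^1(1-s)Q''(sx)\,\mathrm ds$ is convex. Its value at $0$ is $\frac{nd}2(\frac1a+\frac1b)$. Put $N_n=\frac12nd(n+1)$. By (F2),
$$\frac12\|\phi\|^2\le\frac1{N_n}\cdot\frac\kappa4\|\sigma\|^2.\tag{4.1}$$

*Step 1: $n\le5$.* By (4.1) and convexity, it suffices to check that $Q(x)/x^2<N_n$ at $x=0$ and at $x=0.47$.

| $n$ | $a$ | $b$ | value at $0$ | value at $0.47$ | $N_n$ |
|---|---|---|---|---|---|
| 3 | 0.95 | 0.48 | $<10$ | $<11$ | 12 |
| 4 | 0.96 | 0.42 | $<21$ | $<27$ | 30 |
| 5 | 0.97 | 0.38 | $<37$ | $<57$ | 60 |

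From now on $n\ge6$. By (2.1) and the value of $\mu_6$, we may take
$$a=0.975,\qquad b=\frac{0.179\,n+0.975}{n+1}.$$

*Step 2: rearrangement.* Let $k(x)=\frac2\pi(\arcsin x-x)$. It is nondecreasing and has nonnegative Taylor coefficients, so $k(\xi\cdot\eta)$ is a positive semidefinite kernel. Its operator agrees with $H^2$ on harmonics of every degree other than $1$.

Let $\zeta$ be a coordinate of a uniform point of $S^{d-1}$, and define
$$F(t)=\mathbb E\,k(1-t^2+t^2\zeta),\qquad \Theta(\xi)=\mathbf 1_{\xi_1>0}\,F\Big(\sqrt{1-\xi_1^2}\Big)^{1/2}.$$
Thus $F(t)$ is the $k$-energy of the uniform probability on a parallel of radius $t$.

Suppose $\|\sigma\|=1$. For $s\ge0$ let $G=\{\phi>s\}$, which has measure at most $\frac12$. Let $G^*$ be the cap of the same measure centred at $e_1$. Then
$$\mathbb E\,\phi\mathbf 1_G=\mathbb E\,\sigma H\mathbf 1_G\le\Big(\iint_{G\times G}k\Big)^{1/2}\le\Big(\iint_{G^*\times G^*}k\Big)^{1/2}\le\mathbb E\,\Theta\mathbf 1_{G^*}.$$
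The middle inequality is (F3). The last is the triangle inequality for the energy seminorm, after decomposing $G^*$ into parallels. It follows that $\mathbb E(\phi-s)_+\le\mathbb E(\Theta-s)_+$. In particular $|\phi|\le\sqrt{k(1)}<a$, and
$$\mathbb E\,\Phi(\phi)\le\mathbb E\,\Phi(\Theta)\tag{4.2}$$
for every convex $\Phi$ on $(-\infty,a)$ that vanishes on $(-\infty,0]$.

*Step 3: a bound for $F$.* Set
$$(y,L)=(12,2)\ \text{ for } n=6,7,\qquad (y,L)=(16,4)\ \text{ for } n\ge8.$$
We claim that
$$\big(1-\sqrt{F(t)}/a\big)^{-d}\le\max\{y,\sqrt L\,t^{-d/2}\}.\tag{4.3}$$
With $Z=\sqrt{(1-\zeta)/2}$ we have
$$F(t)=1-\frac2\pi+\frac2\pi t^2-\frac4\pi\mathbb E\arcsin(tZ).$$
So $F''''\le0$, $F(0)=1-\frac2\pi$, $F(1)=0$, and
$$F'(0)=-\frac4\pi\mathbb EZ,\qquad e_d:=-F'(1)=\frac4\pi\Big(\mathbb E(1-\zeta^2)^{-1/2}-1\Big).$$
For $d=5$ we have $\mathbb EZ=\frac{24}{35}$. Moreover $\mathbb EZ$ increases with $d$, since $|\zeta|$ decreases stochastically and $\sqrt{1+\zeta}+\sqrt{1-\zeta}$ decreases in $|\zeta|$.

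Because $F''''\le0$, $F$ lies below its cubic Hermite interpolant at $0$ and $1$. This gives
$$F(t)\le(1-t)^2(0.364-0.146\,t)+e_dt^2(1-t).$$
Put $p=\sqrt t$. Since $(1+p)^2\le2(1+t)$ and $2(1+t)(0.364-0.146\,t)<0.9<a^2$,
$$F(t)\le a^2(1-p)^2+e_dp^4(1+p)(1-p).\tag{4.4}$$
Let $\lambda=L^{-1/(2d)}$ and $p_*=y^{-1/d}/\lambda$. We check that
$$e_dp_*^3(1+p_*)\le2a^2(1-\lambda).\tag{4.5}$$

- For $d=5$, $e_5=\frac32-\frac4\pi$. The left side is below $0.104$ and the right side is above $0.127$.
- For $d=6$, $e_6=\frac4\pi(\frac{32}{9\pi}-1)$. The left side is below $0.099$ and the right side is above $0.106$.
- For $d\ge7$, the identity $\mathbb E(1-\zeta^2)^{-1}=\frac{d-2}{d-3}$ gives $e_d\le\frac2{\pi(d-3)}$. The left side is at most $\frac4{\pi(d-3)}512^{-1/d}$, and the right side is at least $\frac{1.9\log2}d2^{-1/d}$. Now use $\frac4\pi<1.9\log2$ and $\frac d{d-3}\le256^{1/d}$.

For $p\le p_*$, (4.4) and (4.5) give $F(t)\le a^2(1-\lambda p)^2$, which is (4.3). For $p\ge p_*$, (4.3) follows because $F$ is nonincreasing.

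*Step 4: conclusion.* Let $x_1=a(1-y^{-1/d})$ and $\Phi(x)=((1-x/a)^{-d}-y)_+$. We use convexity of $Q/x^2$ on $[0,x_1]$, and the fact that the second term of $Q$ is nonpositive and decreasing. This gives $Q(x)\le C_1N_nx^2+\Phi(x)$ on $[0,a)$, where
$$C_1=\max\left\{\frac{1/a+1/b}{n+1},\ \frac{y-1}{aN_n(1-y^{-1/d})^2}\right\}.$$
Put $x_*=\sqrt{1-p_*^4}$. By (4.3) and (2.1), for $s\ge y$,
$$\mathbb P\big((1-\Theta/a)^{-d}>s\big)\le\frac{\mu L}{2x_*s^2}.$$
Hence $\mathbb E\,\Phi(\Theta)\le\mu L/(2x_*y)$.

For $x>x_1$ and $Y=(1-x/a)^{-d}$ we have $x\Phi'(x)\ge Y\log Y\ge2\Phi(x)$. So $\Phi(x)/x^2$ is nondecreasing. Applying (4.2) to $\sigma/\|\sigma\|$ therefore gives $\mathbb E\,\Phi(\phi)\le\|\sigma\|^2\,\mathbb E\,\Phi(\Theta)$. Together with (4.1),
$$\mathbb E\,\Xi(\phi)\le(C_1+C_2)\frac\kappa4\|\sigma\|^2,\qquad C_2=\frac{2\mu L}{\kappa x_*y}.$$
The constants satisfy the following bounds.

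| | $n=6$ | $n=7$ | $n\ge8$ |
|---|---|---|---|
| $C_1$ | $<0.71$ | $<0.59$ | $<0.58$ |
| $C_2$ | $<0.26$ | $<0.24$ | $<0.35$ |

For the last column it suffices to evaluate at $n=8$. Both entries defining $C_1$ decrease in $n$, since $(n+1)b$, $d(1-16^{-1/d})$ and $N_n/d^2$ increase. By (2.1),
$$C_2\le\sqrt{\frac\pi8}\,\frac{n+1}{\sqrt{nd}}\,\big(d(1-64^{-2/d})\big)^{-1/2},$$
and this bound also decreases. In every case $C_1+C_2<1$. ∎

## 5. Proofs of Theorems 1 and 2

### Proof of Theorem 1

Assume $I_K(\frac12)\ge\omega_d$. The maximum in Proposition 5 is attained at $s=T(M)$, where
$$T(x)=\max\{-1,\min\{1,2d\cdot x/\kappa\}\}.$$

We first choose the origin. For $o\in\mathbb R^n$ let $M^o$ be the imbalance function of $K-o$. Consider the continuous vector field $\mathcal V(o)=\mathbb E\,T(M^o(\theta))\theta$.

Suppose $K\subset\{x:(x-o)\cdot e>0\}$ with $|e|=1$. If $\theta\cdot e>0$ and $\theta'$ is the reflection of $\theta$ in $e^\perp$, then $M^o(\theta)\ge M^o(\theta')$. For $\theta$ near $e$ these two numbers have opposite signs. Hence $\mathcal V(o)\cdot e>0$.

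It follows that $\mathcal V$ points inward on large spheres and does not vanish outside $K$. By Brouwer's theorem it vanishes at a point of $K$, which we take as the origin. Then $\sigma=T(M)$ is odd, orthogonal to the linear functions, and $|\sigma|\le1$.

Since $A\ge w^d$,
$$w^n\,\mathbb E_{\theta^\perp}\Psi(\rho/w)=d\,\mathbb E_{\theta^\perp}\rho^n-nwA+w^n\le d\,(\mathbb E_{\theta^\perp}\rho^n-w^n).$$
The right side has average $d\,\mathbb E(1-w^n)$. Put $\mathcal G=\mathbb E\big[w^n\,\mathbb E_{\theta^\perp}\Psi_*(\rho/w)\big]$. Proposition 5 and $b=a-\frac54\kappa$ give
$$\mathcal G+\frac\kappa4\|\sigma\|^2\le d\,\mathbb E\,\sigma M.\tag{5.1}$$
On the other hand, $\phi=H\sigma$ is odd, so it has mean zero on every great subsphere. By (2.2) and $w\le1$,
$$d\,\mathbb E\,\sigma M=d\,\mathbb E\,\phi\rho^n=\mathbb E\Big[w^n\,\mathbb E_{\theta^\perp}\,d\cdot\phi\big((\rho/w)^n-1\big)\Big]\le\mathcal G+\mathbb E\,\Xi(\phi).$$
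Thus $\frac\kappa4\|\sigma\|^2\le\mathbb E\,\Xi(\phi)$, and Proposition 6 forces $\sigma=0$. Then $M=0$, so $w=1$ by (3.1). Now (5.1) gives $\mathbb E\,\Psi_*(\rho)=0$, that is, $K=B$. ∎

### Proof of Theorem 2

The function $o\mapsto\int_\Omega(|x-o|-|x|)\,\mathrm dx$ is $C^1$ and coercive. Place the origin at a minimum point, so that
$$\int_\Omega\frac x{|x|}\,\mathrm dx=0.\tag{5.2}$$
Define $\rho(\xi)^n=n\int_0^\infty\mathbf 1_\Omega(r\xi)r^d\,\mathrm dr$. Then $\mathbb E\rho^n=1$ and $M=H(\rho^n)$, and both $\rho^n$ and $M$ are orthogonal to the linear functions. Rearranging $\Omega$ along rays gives
$$\mathbb EA=\frac d{n\omega_n}\int_\Omega\frac{\mathrm dx}{|x|}\le\mathbb E\rho^d=1-\frac1n\mathbb E\,\Psi(\rho).$$
We claim that $\mathbb EA<1-\|M\|^2$. If $M=0$, this holds because $\int_\Omega|x|^{-1}<\int_B|x|^{-1}$. If $M\ne0$, it suffices to prove that $\mathbb E\,\Psi(\rho)>n\|M\|^2$.

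The functions $k_\xi(\theta)=\operatorname{sgn}(\theta\cdot\xi)-n\mu\,\theta\cdot\xi$ have $\|k_\xi\|^2=1-n\mu^2$. We have $M=\mathbb E_\xi\,\rho(\xi)^nk_\xi$ and $HM(\xi)=\mathbb E\,k_\xi M$. Hence $\|M\|^2$ and $\sup|HM|$ are both at most $1-n\mu^2$. This number is less than $0.364$ for all $n$, and less than $0.297$ for $n\le5$.

For $n\ge3$, Proposition 6 therefore applies to $\sigma=1.58M$. With (2.2) it gives
$$a\,\mathbb E\,\Psi(\rho)\ge\Big(1.58\,d-\frac\kappa4\,1.58^2\Big)\|M\|^2>an\|M\|^2.$$
For $n=3$ the bracket exceeds $2.92$, while $3a<2.86$. For $n\ge4$ it exceeds $1.58\,d-0.4>n$.

For $n=2$ take $\phi=3HM$. Then $|\phi|<0.57$ and $\|\phi\|\le\frac2\pi\|M\|$. Since $\phi$ is odd,
$$3\|M\|^2-\mathbb E\,\Psi(\rho)\le\mathbb E\,\Xi_0(\phi)=\mathbb E\frac{\phi^2}{1-\phi^2}<\|M\|^2.$$

This proves the claim. So $A(\theta)<1-M(\theta)^2$ for some $\theta$. The function $u=\mathbf 1_{x\cdot\theta>0}$ has $\|Du\|(\Omega)=\omega_dA(\theta)$. By Hölder's inequality,
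$$\|u-u_\Omega\|_{L^q(\Omega)}\ge\tfrac12\omega_n^{1/q}(1-M(\theta)^2).$$
The theorem follows. ∎

## 6. High dimensions

We prove Theorems 3 and 4 by contradiction, along a sequence of counterexamples with $n\to\infty$. The constants $c,C>0$ are independent of $n$. Let $m$ be Lebesgue measure divided by $\omega_n$, and let $X,Y$ be independent uniform points of $\Omega$. Since $\mathbb P(|X-Y|<r)\le r^n$, each fixed negative power of $|X-Y|$ is uniformly integrable as $n\to\infty$.

### 6.1. A quadratic estimate

For a bounded parameter $z=z_n\ge0$ put
$$S_\theta(x)=\sqrt n\,x\cdot\theta-\tfrac z2(|x|^2-1).$$
For bounded integrable $f$, let $R_\theta f$ be the density of the image of $f\,\mathrm dm$ under $S_\theta$. For $z=0$ this is a rescaled Radon transform.

Let $p(s)=p(0)(1-s^2/n)_+^{(n-3)/2}$ be the density of $\sqrt n\,\theta_1$. It converges to the standard Gaussian density $\varphi$ in every $C^j_{\rm loc}$. For fixed $j$ and large $n$, $|p^{(j)}(s)|\le C_j/(1+|s|)$. Plancherel's theorem and Fubini's theorem give, as in [8, 11] for $z=0$,
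$$\mathbb E\int|(R_\theta f)^{(j)}|^2\,\mathrm ds=\iint f(x)f(y)G_j(x,y)\,\mathrm dm\,\mathrm dm,\tag{6.1}$$
$$G_j(x,y)=\frac{(-1)^j}{|x-y|^{2j+1}}\,p^{(2j)}\!\left(\frac{z(|x|^2-|y|^2)}{2|x-y|}\right),$$
for fixed $j$ and large $n$. In particular $R_\theta f$ has a $C^1$ representative for almost every $\theta$, and we always use it.

**Lemma 7.** *Suppose $|X-Y|\to\sqrt2$ in probability. Choose the origin as in (5.2), and put*
$$f=\mathbf 1_\Omega-\mathbf 1_B,\qquad\varepsilon(x)=\big||x|^{-1}-1\big|,\qquad\delta=\int|f|\varepsilon\,\mathrm dm=-\int\frac f{|x|}\,\mathrm dm,$$
$$N(\theta)=\sup|R_\theta f|+\sup|(R_\theta f)'|+\Big|\int_z^\infty R_\theta f\Big|.$$
*Then $\mathbb EN^2=o(\delta)$.*

*Proof.* Write $r=|x|$, $r'=|y|$, $u=x\cdot y/(rr')$, and $\mathrm d\nu=|f|\,\mathrm dm$.

*Step 1: $\delta\to0$.* We have $1-u\le\min\{2,|x-y|^2/(2rr')\}$. By (5.2), $u$ has mean zero for the pair $(X,Y)$. Hence $\liminf\mathbb E|X|^{-1}\ge1$. Since $0\le\delta=\frac nd-\mathbb E|X|^{-1}$, we get $\delta\to0$.

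*Step 2: second moments.* For $0\le s\le\frac12$,
$$m\{\varepsilon\le s\}=(1-s)^{-n}-(1+s)^{-n}\le3nse^{2ns}.\tag{6.2}$$
Let $0\le g\le\frac12$ be a function of $\xi=x/|x|$, and put $\Lambda=3n\,\mathbb E\,g^2e^{2ng}$. For $0<s\le1$, applying (6.2) on each ray gives
$$s\int g\,\mathrm d\nu\le\delta+\int(sg-\varepsilon)_+\,\mathrm dm\le\delta+s^2\Lambda.$$
Therefore $\int g\,\mathrm d\nu\le2\delta+2\sqrt{\Lambda\delta}$.

Let $\eta\le2$ be the mass of $\nu$. Taking $g=1/n$ gives $\eta^2\le Cn\delta$.

Next take $g=|\xi\cdot T\xi|/16$, where $T$ is symmetric and traceless with Hilbert–Schmidt norm $1$. For a standard Gaussian vector $\gamma$, Jensen's inequality in $|\gamma|^2$ gives
$$\mathbb E\,e^{\pm n\xi\cdot T\xi/4}\le\mathbb E\,e^{\pm\gamma\cdot T\gamma/4}=\det(\mathrm{Id}\mp T/2)^{-1/2}\le C.$$
So $\Lambda\le C/n$. Hence the traceless parts of $\int\xi\otimes\xi\,\mathrm d\nu$ and $\int\xi\otimes\xi\,f\,\mathrm dm$ have norm at most $C(\delta+\sqrt{\delta/n})=o(\sqrt\delta)$. Since $\int f\,\mathrm dm=0$, we obtain
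$$\iint u^2f(x)f(y)\,\mathrm dm\,\mathrm dm=o(\delta),\qquad\iint u^2\,\mathrm d\nu\,\mathrm d\nu\le C\delta,\qquad\sup_x\int u^2\,\mathrm d\nu(y)=o(1).\tag{6.3}$$

*Step 3: error terms.* We claim that
$$\mathcal R=\varepsilon(x)\varepsilon(y)+(\varepsilon(x)+\varepsilon(y))|u|+|u|^3+|x-y|^{-5}\mathbf 1_{|x-y|<1/2}$$
satisfies $\iint\mathcal R\,\mathrm d\nu\,\mathrm d\nu=o(\delta)$. The first term gives $\delta^2$, and the second gives $o(\delta)$ by (6.3). For the last two we may assume $\varepsilon(y)\le\varepsilon(x)$, by symmetry.

Fix $\tau\in(0,1)$. The pairs with $\varepsilon(y)>\tau^2/8$ have measure at most $64\delta^2/\tau^4$. For given $x$, the remaining $y$ with $|u|>\tau$ have $m$-measure at most $6n\varepsilon(x)e^{-n\tau^2/4}$. This follows from (6.2) and $\mathbb P(|\theta_1|>\tau)\le2e^{-n\tau^2/2}$. Hence $\iint|u|^3\,\mathrm d\nu\,\mathrm d\nu\le C\tau\delta+o(\delta)$, and $\tau$ is arbitrary.

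For the singular term, fix $x$. The relevant radii $|y|$ lie in an interval of length at most $3\varepsilon(x)$. Any sphere has area at most $n\omega_nt^d$ inside a ball of radius $t$. So the integral in $y$ is at most $Cn2^{-n}\varepsilon(x)$. This proves the claim.

*Step 4: expansion of the kernel.* Fix a smooth $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. By the one-dimensional Sobolev inequality,
$$N^2\le C\Big(\int|R_\theta f|^2+\int|(R_\theta f)''|^2+\Big|\int\chi R_\theta f\Big|^2\Big).$$
Thus $\mathbb EN^2\le C\iint f(x)f(y)G\,\mathrm dm\,\mathrm dm$, where
$$G=G_0+G_2+\mathbb E\,\chi(S_\theta(x))\chi(S_\theta(y)).$$
This is a function $G(r,r',u)$, symmetric in $r,r'$. From its formula:

- $|G|\le C(1+|x-y|^{-5})$ everywhere.
- Its derivatives up to order three are bounded by $C$ on $[\frac12,2]^2\times[-\frac12,\frac12]$.
- $|\partial_{r'}G|+|\partial_uG|\le C$ on $(0,\infty)\times[\frac12,2]\times[-\frac12,\frac12]$.

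For the last two bounds, note that $|x-y|\ge r'\sqrt{1-u^2}>0.4$ there, and use the decay of the derivatives of $p$. It follows that
$$\big|G-G(r,1,0)-G(1,r',0)+G(1,1,0)-G_u(1,1,0)u-\tfrac12G_{uu}(1,1,0)u^2\big|\le C\mathcal R.$$
Indeed, if $|u|\le\frac12$ and both radii lie in $[\frac12,2]$, use Taylor's formula. If $|u|\le\frac12$ and exactly one radius does, use the third bound and the fact that $\varepsilon\ge\frac12$ at the other point. In all other cases use the first bound.

Now integrate against $f(x)f(y)$. Terms depending on at most one point vanish, since $\int f\,\mathrm dm=0$. The term in $u$ vanishes by (5.2). The rest is $o(\delta)$, by (6.3) and Step 3. ∎

### 6.2. Proof of Theorem 3

Take $z=0$ and let $q=R_\theta\mathbf 1_B$. Then $q(s)=q(0)(1-s^2/n)_+^{d/2}$ and $q(0)\to(2\pi)^{-1/2}$. Suppose that, along a sequence, $\Omega$ is not a ball and
$$\mathbb E\sup R_\theta\mathbf 1_\Omega\ge q(0).\tag{6.4}$$

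Let $\mathcal E_j(\Omega)=|p^{(2j)}(0)|\,\mathbb E|X-Y|^{-2j-1}$ be the quantity (6.1) for $f=\mathbf 1_\Omega$. By the Riesz rearrangement inequality,
$$\mathcal E_j(\Omega)\le\mathcal E_j(B)\longrightarrow\frac1{2\pi}\int\tau^{2j}e^{-\tau^2}\,\mathrm d\tau.$$
For $J\ge1$ let $P_J(\tau)=\sum_{j=0}^J\tau^{2j}/(2^jj!)$. Fourier inversion, Cauchy–Schwarz and (6.4) give
$$q(0)^2\le\frac1{2\pi}\int\frac{\mathrm d\tau}{P_J}\cdot\sum_{j=0}^J\frac{\mathcal E_j(\Omega)}{2^jj!}.$$
Letting $n\to\infty$,
$$1\le\int\frac{\mathrm d\tau}{P_J}\left(\frac1{2\pi}\int P_Je^{-\tau^2}\,\mathrm d\tau-\limsup\big(\mathcal E_0(B)-\mathcal E_0(\Omega)\big)\right).$$
Both integrals tend to $\sqrt{2\pi}$ as $J\to\infty$. Therefore $\mathbb E|X-Y|^{-1}\to2^{-1/2}$. The Riesz inequality also gives $\limsup\mathbb E|X-Y|^{-2}\le\frac12$. So $|X-Y|\to\sqrt2$ in probability, and Lemma 7 applies.

We have $q(0)-q(s)\ge c\min\{s^2,1\}$ and $R_\theta f(s)-R_\theta f(0)\le2N\min\{|s|,1\}$. Hence
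$$\sup R_\theta\mathbf 1_\Omega\le q(0)+R_\theta f(0)+CN^2.$$
Since $\mathbb ER_\theta f(0)=-p(0)\delta$, averaging and using (6.4) gives $0\le-p(0)\delta+o(\delta)$. This is impossible, because $\delta>0$. ∎

### 6.3. Proof of Theorem 4

Suppose that, along a sequence, $\Omega=K$ is convex and not a ball, and $I_K(v)\ge I_B(v)$. By symmetry we may assume $v_0\le v\le\frac12$.

The level set $\{S_\theta=z\}$ is a sphere or hyperplane orthogonal to $\partial B$. Choose $z\in[0,\sqrt n)$ so that $B\cap\{S_\theta>z\}$ is the minimizer for $I_B(v)$. Note that
$$S_\theta(r\xi)>z\iff\sqrt n\,\xi\cdot\theta>\zeta(r):=\tfrac z2(r+r^{-1}).$$
Thus $v\le\mathbb P(\sqrt n\,\theta_1>z)$, so $z$ is bounded. Pass to a subsequence with $z\to z_\infty$.

We have $|\nabla S_\theta|=\sqrt n\,\ell(S_\theta)$, where $\ell(s)=\sqrt{1+(z^2-2zs)/n}$. The coarea formula and lower semicontinuity of perimeter give
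$$P(\{S_\theta>s\};K)\le\omega_n\sqrt n\,\ell(s)R_\theta\mathbf 1_K(s).\tag{6.5}$$
For the ball,
$$q(s):=R_\theta\mathbf 1_B(s)=\int_0^1p\Big(\frac{s+z(r^2-1)/2}r\Big)nr^{n-2}\,\mathrm dr\longrightarrow\varphi(s)\quad\text{in }C^2_{\rm loc}.$$
So $v\to\int_{z_\infty}^\infty\varphi$ and $I_B(v)/(\omega_n\sqrt n)=\ell(z)q(z)\to\varphi(z_\infty)$.

*Step 1: Lemma 7 applies.* By (F1) and $I_K(v)\ge c\sqrt n\,\omega_n$, the Cheeger constant of $K$ is at least $c\sqrt n$. Cheeger's inequality gives $\operatorname{Var}g(X)\le\frac Cn\mathbb E|\nabla g(X)|^2$ for Lipschitz $g$.

For this step only, put the centroid at the origin. Applying the inequality to linear functions and to $|x|$, we find along a subsequence that $|X|\to L<\infty$ and $X\cdot Y\to0$ in probability. Also $L\ge1$, because $\mathbb P(|X|<r)\le r^n$.

Thus the distance between two independent points, each uniform in $K$ or in $LB$, tends to $\sqrt2L$. Apply (6.1) with parameter $0$ and $j=0,2$ to $\mathbf 1_K-L^{-n}\mathbf 1_{LB}$. The right side tends to zero. So, for suitable directions $\theta$, the density of $\sqrt n\,X\cdot\theta$ converges uniformly to the centred Gaussian density of variance $L^2$. Cutting with a half-space gives
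$$I_K(v)/(\omega_n\sqrt n)\le\varphi(z_\infty)/L+o(1).$$
Hence $L=1$. We now use the origin and notation of Lemma 7. This origin lies in $K$, by (5.2).

*Step 2: correcting the volume.* Put $h=-(\ell q)'(z)/q(z)$, so that $h\to z_\infty$. Define
$$\mathcal L_\theta g(s)=\ell(s)R_\theta g(s)-h\int_s^\infty R_\theta g.$$
By the choice of $h$, the function $\mathcal L_\theta\mathbf 1_B$ is stationary at $z$. We claim that
$$\mathcal L_\theta f(z)\ge-CN(\theta)^2.\tag{6.6}$$
If $N\ge c$, this follows from $|\mathcal L_\theta f(z)|\le CN$. If $N<c$ with $c$ small, there is $s$ with $|s-z|\le CN$ and $\int_s^\infty R_\theta\mathbf 1_K=v$. By (6.5) and $I_K(v)\ge I_B(v)$,
$$0\le\mathcal L_\theta\mathbf 1_K(s)-\mathcal L_\theta\mathbf 1_B(z)\le\mathcal L_\theta f(z)+CN|s-z|+C|s-z|^2.$$
This proves (6.6).

*Step 3: the gain.* We have $\mathbb E\,\mathcal L_\theta f(z)=\int f(x)W(|x|)\,\mathrm dm$, where
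$$W(r)=\ell(z)\frac{p(\zeta(r))}r-h\int_{\zeta(r)}^\infty p,\qquad -C\le W(r)\le\frac Cr.$$
In $C^1_{\rm loc}(0,\infty)$, $W$ converges to a function $W_\infty$ with $W_\infty(\infty)=0$ and
$$W_\infty(1)=\varphi(z_\infty)-z_\infty\int_{z_\infty}^\infty\varphi>0,$$
$$W_\infty'(r)=\frac1{r^2}\,\varphi\big(\tfrac{z_\infty}2(r+r^{-1})\big)\Big(\frac{z_\infty^2}4(r-r^{-1})^2-1\Big).$$
So $W_\infty'(1)<0$. On $(1,\infty)$, $W_\infty$ first decreases and then possibly increases to $0$. Consequently there is a fixed $r_1<1$ such that, for large $n$,
$$W(1)-W(r)\ge c(1-r^{-1})\quad(r\ge1),\qquad W(r)-W(1)\ge c(r^{-1}-1)\quad(r_1\le r\le1).$$
It follows that, for every $\rho>0$ and large $n$,
$$\int_1^\rho(W(1)-W(r))\,nr^{n-1}\,\mathrm dr\ge\frac c2\int_1^\rho(1-r^{-1})\,nr^{n-1}\,\mathrm dr.$$
For $\rho\ge r_1$ this is immediate. For $\rho<r_1$, the radii below $r_1$ cost at most $Cr_1^n$, whereas $\int_{r_1}^1(r^{-1}-1)nr^{n-1}\,\mathrm dr\sim1/n$.

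Apply this on each ray, with $\rho$ the radial function of $K$. Since $\int f\,\mathrm dm=0$, we get $\mathbb E\,\mathcal L_\theta f(z)\le-c\delta/2$. By (6.6) and Lemma 7, the same quantity is at least $-o(\delta)$. This contradicts $\delta>0$. ∎
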